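# Anomalous scaling of the critical self-energy of weakly interacting bosons: A proof in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the zero-frequency self-energy of weakly interacting bosons at the condensation temperature, within the classical $O(2)$ field theory on the cubic lattice. Approximate renormalization group calculations give $\Sigma(\mathbf k)-\Sigma(0)\propto|\mathbf k|^{2-\eta}$ with $\eta>0$, whereas the infrared bound guarantees only $\eta\ge0$. Without any truncation, we prove that $\Sigma(\mathbf k)-\Sigma(0)\ge c|\mathbf k|^{2-\eta_0}$ at small wave vectors, with $\eta_0>0$ independent of the interaction strength. The bound sets in at the expected crossover scale, up to an arbitrarily small power of the coupling. It also shows that the three-dimensional XY model has a strictly positive anomalous dimension.

## I. Introduction

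At the transition temperature of a dilute Bose gas, fluctuations on scales beyond the thermal wavelength $\lambda_{\rm th}$ are described by a classical complex field with a quartic interaction [1]. The self-energy of this field is perturbative only above a crossover scale $k_c$ proportional to the scattering length $a$. Hasselmann, Ledowski and Kopietz [2] followed it through the crossover with the functional renormalization group. In units with $\hbar^2/2m=1$ they wrote

$$\Sigma(\mathbf k)-\Sigma(0)=k_c^2\,\sigma(|\mathbf k|/k_c),\tag{1.1}$$

and found that $\sigma$ vanishes at small argument with the anomalous power $2-\eta$. Their flow equations had to be truncated, and $\eta$ ranged from $0.008$ to $0.104$ depending on the truncation.

Later work has refined the approximations [3,4]. Simulations give $\eta=0.03810(8)$ [5], and the conformal bootstrap, which assumes a conformally invariant limit, gives $\eta=0.038176(44)$ [6]. Much less has been proved. The infrared bound [7] and Simon's inequality [8] give $0\le\eta\le1$, which still allows a self-energy of order $\mathbf k^2$. Rotational invariance of scaling limits was established recently [9]. For the Ising model there are also the bound $\eta\le1/2$ [10] and certified bootstrap bounds that are conditional on conformal invariance [11]. To our knowledge, the infrared bound for the three-dimensional $O(2)$ model has not been improved.

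Here we prove that the scaling is anomalous. We regularize the classical theory on a lattice whose spacing, of order $\lambda_{\rm th}$, is the unit of length. The coupling is then $g\propto a/\lambda_{\rm th}$, and $k_c\propto g$. Let $G$ be the two-point function.

**Main result.** *For every $\delta>0$ there are positive constants $\eta_0$, $C$, $c$, depending only on $\delta$, with the following property. For every $g>0$, at and above the critical temperature,*

$$G(x)\le C|x|^{-1-\eta_0}\qquad\text{for } |x|\ge g^{-1-\delta}.\tag{1.2}$$

*At the critical point,*

$$\Sigma(\mathbf k)-\Sigma(0)\ge c\,|\mathbf k|^{2-\eta_0}\qquad\text{for } 0<|\mathbf k|\le c\min(1,g^{1+\delta}).\tag{1.3}$$

The proof is by contradiction. Section II collects the correlation inequalities we need. In Sec. III we show that if (1.2) fails, the field is nearly Gaussian on most scales. This is a version of the Jost–Schroer theorem [12].

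In Sec. IV we express the fourth cumulant through two random lines. The cumulant cannot be small if the lines meet with appreciable probability, as Brownian paths do in three dimensions. The link between intersections and non-Gaussian behavior is classical [13,14], and related loops for two copies of the XY model appear in Ref. [15].

The central part of the work is Sec. V. The difficulty is that we have no control over the exceptional, non-Gaussian scales, and these could make the intersections cluster on rare configurations. We weight each intersection in such a way that correlations between distant intersections factorize. Section VI completes the proof, and Sec. VII discusses its limits.

## II. Effective classical field theory

### A. Model and known inequalities

The action of the complex field $\psi$ on $\mathbb Z^3$ is

$$S=\sum_x\Big[(6+r)|\psi_x|^2+\frac g2|\psi_x|^4\Big]-\sum_{\langle xy\rangle}(\bar\psi_x\psi_y+\bar\psi_y\psi_x).\tag{2.1}$$

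Averages are defined in a box with $\psi=0$ outside, followed by the infinite-volume limit. Put $G(x)=\langle\psi_0\bar\psi_x\rangle$, and let $r_c$ be the infimum of the $r$ for which $G$ is summable. We always take $r\ge r_c$, and we write

$$\gamma(s)=G(\lceil s\rceil e_1)^{1/2},\qquad z(s)=s\,\gamma(s)^2 .$$

A monomial is a product of factors $\psi_x$ and $\bar\psi_x$, called *legs*. Its *charge* is the number of unbarred legs minus the number of barred legs. We use four known facts.

(i) Averages of monomials are nonnegative. They increase with the box and decrease when $r$ is raised at any site [16,17].

(ii) The state is reflection positive in the coordinate and diagonal planes. The function $\gamma$ is nonincreasing and, with an absolute constant [7,15,18],

$$G(x)\le\gamma(|x|_\infty)^2\le C/(1+|x|).\tag{2.2}$$

Translation by one of the nine vectors $e=e_i$ or $e_i\pm e_j$ acts as a positive contraction $T$ on the corresponding Hilbert space. Since $\|T^n(1-T)^l\|\le C_ln^{-l}$, finite differences along $e$ obey

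$$|\nabla_e^lG(x)|\le C_l\,|e\cdot x|^{-l}\,\gamma(c|e\cdot x|)^2\tag{2.3}$$

for large $|e\cdot x|$. For each $x$, three of these vectors with $|e\cdot x|\ge|x|_\infty$ generate the lattice.

(iii) Let $\phi={\rm Re}\,\psi$ and $\phi(h)=\sum_xh_x\phi_x$ with $h\ge0$. The Lee–Yang theorem [17] implies that the cumulants of $\phi(h)$ satisfy $|\kappa_{2l}|\le C_l|\kappa_4|^{l/2}$ for $l\ge2$ [19].

(iv) The random walk representation [14] writes the average of a monomial as a sum over pairings of unbarred with barred legs. Each pair is joined by a walk, and all weights are positive. The local time $\tau$ of a walk acts on everything else by shifting $r$ to $r+g\tau_x$.

Fix all walks except those within one group of legs, and sum over the pairings and walks of that group. The result is the average of the group with $r$ raised, which by (i) is at most its original average. Hence, if $\mathcal F$ is a family of partitions of the legs of $A$ and every pairing refines some member of $\mathcal F$, then

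$$\langle A\rangle\le\sum_{P\in\mathcal F}\ \prod_{A'\in P}\langle A'\rangle .\tag{2.4}$$

In particular $\langle A\rangle\le W(A)$, where $W(A)$ is the Wick sum with propagator $G$. We call the pairs of a pairing *edges*.

### B. A quadratic correlation inequality

For any two monomials,

$$\langle AB\rangle\langle A\bar B\rangle\ge\langle A\rangle^2\langle B\rangle^2 .\tag{2.5}$$

A special case appears in Ref. [17], and the analogue for discrete Gaussians is due to Regev and Stephens-Davidowitz [20].

To prove (2.5), first take ferromagnetic plane rotators and let $F(s)=\langle e^{is\cdot\theta}\rangle$. Following Ginibre, introduce a second copy and put $\theta=\alpha+\beta$, $\theta'=\alpha-\beta$. The bond energy becomes $2\cos\alpha_{xy}\cos\beta_{xy}$. Expanding its exponential gives

$$F(s)F(s')=\sum_\nu c_\nu\,F_\nu(s+s')F_\nu(s-s'),\qquad F_\nu(s)=\int d\alpha\,e^{is\cdot\alpha}\prod_{xy}\cos^{\nu_{xy}}\alpha_{xy},$$

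with $c_\nu\ge0$ and $F_\nu$ real. Setting $s'=0$ shows that $F(s)=\sum c_\nu F_\nu(s)^2$, so the Cauchy–Schwarz inequality gives (2.5) for rotators. A second use of Cauchy–Schwarz extends it to polynomials with nonnegative coefficients. Finally, the field $\psi$ is a limit of block sums of ferromagnetic rotators [17].

There are two consequences. The first is Ginibre's inequality

$$\langle AB\rangle+\langle A\bar B\rangle\ge2\langle A\rangle\langle B\rangle.\tag{2.6}$$

For the second, let $B$ consist of $\nu$ pairs $\psi_x\bar\psi_y$. Suppose that $G\ge G_-$ within each pair and $G\le G_+$ between any two legs. Add one pair at a time in (2.5), and bound the unwanted factor by its Wick sum. This gives

$$\langle B\rangle\ge c_\nu\,G_+^\nu\,(G_-/G_+)^{C_\nu}.\tag{2.7}$$

## III. Consequences of a vanishing anomalous dimension

Suppose that (1.2) fails for some $\delta$, whatever $\eta_0$ and $C$ are. By (2.2) there is then a sequence of parameters $(g,r)$ and of powers of two $L\to\infty$ with

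$$z(L)\ge L^{-o(1)},\qquad g\ge c\,L^{-1/(1+\delta)} .\tag{3.1}$$

The symbol $o(\cdot)$ will refer to this sequence.

### A. Good scales

We need the following rigidity property, derived in Appendix A.

**(R)** Along any sequence of models, let $\rho\to\infty$. Suppose that $z(s)\le Cz(\rho)\max(s/\rho,\rho/s)^{1/2}$ on ranges of $s/\rho$ that exhaust $(0,\infty)$. Then a subsequence of $G(\rho x)/\gamma(\rho)^2$ converges, locally uniformly for $x\ne0$, to $v(|x|)/|x|$ with $v$ nonincreasing.

It follows that for each $0<\epsilon\le1/2$, uniformly in $g$ and $r$,

$$z(s)\le C_\epsilon\,(s/\rho)^\epsilon z(\rho)\qquad(s\ge\rho\ge1).\tag{3.2}$$

This is a substitute for the sliding-scale bound of Ref. [21]. To see it, let $s_*$ maximize $z(s)s^{-\epsilon}$ over $s\ge\rho$. If $s_*/\rho$ were unbounded, (R) at scale $s_*$ would give a nonincreasing $v$ with $v(1)=1$ and $v(s)\le s^\epsilon$, which is impossible. So $s_*\le C_\epsilon\rho$, and (3.2) follows because $\gamma$ is monotone.

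Now put $I=\log_2L$ and $\zeta_i=\log_2z(2^i)$ for $0\le i\le I$. The increments of $\zeta$ are at most one, and $\zeta_i=o(I)$ by (2.2), (3.1) and (3.2). Moreover, $\zeta_i-\epsilon i$ stays within a constant of a nonincreasing sequence, whose total decrease is $\epsilon I+o(I)$.

Apply the Hardy–Littlewood maximal inequality to the increments of that sequence. Outside a set of $C\epsilon I+o(I)$ indices, we get $\zeta_{i'}-\zeta_i\le C_\epsilon+(i-i')/4$ for all $i'\le i$. At these indices, if $i\ge\sqrt I$, property (R) applies and gives $\zeta_{i+1}-\zeta_i\le o(1)$. As $\epsilon$ is arbitrary, the positive increments sum to $o(I)$, and therefore so do the negative ones.

A second use of the maximal inequality shows that all but $o(I)$ indices satisfy $|\zeta_{i'}-\zeta_i|\le o(1)|i'-i|$ for every $i'$. We also discard $o(I)$ indices at both ends, so that $\rho=2^i$ and $L/\rho$ diverge and $z(\rho)\ge\rho^{-0.1}$. The remaining scales $\rho$ are called *good*. By (2.2), (3.2) and (R), uniformly over good scales,

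$$G(x)\le C\gamma(\rho)^2\max\Big\{\Big(\frac{\rho}{1+|x|}\Big)^{1.1},\Big(\frac{\rho}{1+|x|}\Big)^{0.9}\Big\}\quad\text{for all }x,\tag{3.3}$$

$$G(x)=[1+o(1)]\,z(\rho)/|x|\quad\text{for }|x|/\rho\text{ in compact subsets of }(0,\infty).\tag{3.4}$$

### B. Gaussian behavior at good scales

Let $Q$ be a cube whose side is a fixed multiple of a good scale $\rho$, and let $h=1_Q/(\gamma(\rho)|Q|)$. Appendix B shows that

$$\kappa_4(\phi(h))\to0.\tag{3.5}$$

By (iii), all higher cumulants vanish as well. The deviation of $\langle\phi(h)^{2\nu}\rangle$ from its Gaussian value is a sum of the nonnegative terms $W(A)-\langle A\rangle$. Hence, for monomials with $2\nu$ legs,

$$W(A)-\langle A\rangle=o(\gamma(\rho)^{2\nu})\quad\text{on average over positions in }Q.\tag{3.6}$$

### C. Choice of levels

The construction uses five integers $m,p,N,n,K$. They are chosen in this order, each large in terms of $\delta$ and its predecessors, and are fixed before $L\to\infty$. The number $m$ is even and $K$ is a power of two. From now on $C$ and $c$ may depend on the first four, and we write $C_K$ when dependence on $K$ is allowed.

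Let $J=\lfloor\log_KL\rfloor$. Call $j\in\{0,\dots,J\}$ good if $K^j$ is good, and let $d(j)$ be the distance from $j$ to the good integers. Define

$$\lambda(j)=\max_i\big[4d(i)-|i-j|/(100N)\big].$$

This function is $1/(100N)$-Lipschitz and at least $4d$. It is $o(J)$, and it vanishes outside a set of $o(J)$ integers.

Start from $j_0=0$, and let $j_{k+1}$ be a good integer nearest to $j_k+1+\lfloor\lambda(j_k)\rfloor$. Stop at the index $k_e$ for which this target exceeds $J$. The spacing $\ell_k=j_{k+1}-j_k$ lies between $\frac14[1+\lambda(j_k)]$ and $2[1+\lambda(j_k)]$. It equals one unless the whole step lies in $\{\lambda>0\}$. Therefore

$$\ell_k\le9\ell_{k'}\ \text{ if }|k-k'|\le2N,\qquad\sum_{\ell_k>1}\ell_k=o(J),\qquad k_e=J-o(J).\tag{3.7}$$

*Level* $k\ge1$ has radius $\rho_k=K^{j_k}$ and amplitude $\gamma_k=\gamma(\rho_k)$. We set $\gamma_0=\gamma(0)$. By (3.2) and (3.3),

$$c\,K^{-0.55\,\ell_k}\le\gamma_{k+1}/\gamma_k\le K^{-\ell_k/3}.\tag{3.8}$$

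## IV. Diagrams for two replicas

### A. A positive expansion

Let $\psi'$ be an independent copy of $\psi$. Define a real $2\times2$ matrix field $M$ by

$$t=\frac{\psi+\psi'}{\sqrt2}=M_{11}+iM_{21},\qquad q=\frac{\psi-\psi'}{i\sqrt2}=M_{12}+iM_{22}.$$

Then $|\psi|^2+|\psi'|^2={\rm Tr}M^TM$ and $|\psi|^2-|\psi'|^2=-2\det M$, so that

$$|\psi|^4+|\psi'|^4=\tfrac32({\rm Tr}M^TM)^2-{\rm Tr}\,[(M^TM)^2].\tag{4.1}$$

In a finite box we expand the bond factors $\exp(2{\rm Tr}M_x^TM_y)$ and the factors $\exp(\frac g2{\rm Tr}[(M_x^TM_x)^2])$. The latter generate *vertices* of weight $g/2$. The expansion converges absolutely by (4.1), and the unexpanded weight depends only on $|t|^2+|q|^2$.

Each factor $M_{ij}$ has a left index $i$ and a right index $j$, which we call its *color*. Consider a site with $2\nu_1$ factors of color 1 and $2\nu_2$ of color 2. Integration over the phases of $t$ and $q$ gives a sum over pairings of equally colored factors, with a Kronecker delta in the left indices of each pair. This sum is multiplied by

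$$\frac{|t|^{2\nu_1}|q|^{2\nu_2}}{2^{\nu_1+\nu_2}\,\nu_1!\,\nu_2!}.$$

The remaining integral over $|t|^2$ and $|q|^2$ depends only on $\nu_1+\nu_2$.

The contracted indices form *left lines* and *right lines*. At a vertex the left indices are paired as $(12)(34)$ and the right indices as $(23)(41)$. Summing the left indices gives a factor 2 for each closed left line.

Insert four sources, $\Xi^4$ with $\Xi=\sum_xh_x{\rm Re}\,t_x$ and $h\ge0$. We obtain a positive measure $\mathbb D$, of mass $\langle\Xi^4\rangle$, on colored diagrams together with the moduli $|t_x|$, $|q_x|$. Each diagram has two open left lines, which pair the sources, and two open right lines, which also pair them. Let $\mathcal R$ be the event that these two pairings differ.

Once the moduli are integrated out, the weight does not depend on the colors. Sources with indices $11,12,21,22$ therefore select exactly one of the six possibilities in $\mathcal R$. Writing $M_{ij}(h)$ in terms of $\psi$ and $\psi'$ and using $O(2)$ invariance, we find

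$$\mathbb D[\mathcal R]=6\langle M_{11}(h)M_{12}(h)M_{21}(h)M_{22}(h)\rangle=-\kappa_4(\phi(h)).\tag{4.2}$$

### B. Pivotal vertices

Call a vertex *pivotal* if both open left lines pass through it and its four factors have color 1. Let $w_u\ge0$ be polynomials in $|t|^2$ and $|q|^2$, indexed by sites $u$. For a cube $Q$, let $\mathcal N(Q)$ be the number of pivotal vertices in $Q$, where a vertex at $u$ counts with weight $w_u$.

The insertion $t_u^4$ contracts four left indices with the null vector $(1,i)$. It thus selects the diagrams in which all four left lines from $u$ end on sources. These are exactly the diagrams obtained by opening a pivotal vertex.

Exchanging factors 2 and 3 of that vertex preserves the weight and the right pairing, and it changes the left pairing of the sources. At least half of the weight therefore lies in $\mathcal R$:

$$\mathbb D[1_{\mathcal R}\,\mathcal N(Q)]\ge\frac g4\sum_{u\in Q}\langle t_u^4\,w_u\,\Xi^4\rangle .\tag{4.3}$$

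For higher moments, call $p$ pivotal vertices a *chain* if the two lines visit them in the same order or in opposite orders. Any $p^2$ pivotal vertices contain a chain, by the Erdős–Szekeres theorem [22]. Opening the vertices of a chain gives a diagram that contributes, with at least the same weight, to

$$\Gamma(u_1,\dots,u_p)=\Big\langle t_{u_1}^4\bar t_{u_2}^4t_{u_3}^4\cdots\prod_{l=1}^pw_{u_l}\ \Xi^4\Big\rangle .\tag{4.4}$$

All other contributions to (4.4) are nonnegative.

Let $Q$ have side $K^{J_*}$. Divide it into $K^3$ *children*, and repeat down to single sites. For a cube $Q'$ in this hierarchy, let $\mathcal C(Q')$ be the sum of $\prod_lw_{u_l}$ over chains whose vertices lie in pairwise nonadjacent children. For a single site, sum over all chains at that site.

Suppose that $p^2$ nonadjacent children each have $\mathcal N\ge y$. Pick one pivotal vertex in each, with probability proportional to its weight. Some $p$ of them form a chain, so $y^p\le\mathcal C(Q')$. Selecting nonadjacent children greedily by weight now gives

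$$\mathcal N(Q')\le27p^2\max_{\text{children }Q''}\mathcal N(Q'')+K^3\,\mathcal C(Q')^{1/p}.$$

At a single site, counting subsets gives $\mathcal N\le p^2w_u+C\,\mathcal C^{1/p}$.

We iterate these bounds, estimate each maximum by an $\ell^p$ norm, and apply Hölder's inequality to (4.3). The result is

$$g\sum_{u\in Q}\langle t_u^4w_u\Xi^4\rangle\le C_K\,|\kappa_4|^{1-1/p}\Big[\sum_{j=0}^{J_*}(27p^2)^{J_*-j}\,\mathcal C_j^{1/p}+(27p^2)^{J_*}\Big(\sum_{u\in Q}\langle w_u^p\,\Xi^4\rangle\Big)^{1/p}\Big].\tag{4.5}$$

Here $\mathcal C_j=g^p\sum\Gamma(u_1,\dots,u_p)$. The sum runs over tuples in pairwise nonadjacent children of a common cube of side $K^j$, or over $u_1=\dots=u_p$ if $j=0$. Only correlation functions occur in (4.5), so it holds in infinite volume.

## V. The dressed four-point vertex

### A. Definition and power counting

For $k\ge1$, let $f_k(y)=[4\pi n\,z(\rho_k)|y|^2]^{-1}$ on the shell $\rho_k\le|y|\le e^n\rho_k$, and let $f_k=0$ elsewhere. Put

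$$Y_k(u)=\sum_yf_k(y-u)\big(|t_y|^2-|q_y|^2\big)=\sum_yf_k(y-u)\big(\psi_y\bar\psi'_y+\bar\psi_y\psi'_y\big).\tag{5.1}$$

The first form shows that $Y_k^m$ is an admissible weight. The second shows that it has nonnegative coefficients in $\psi,\psi'$, as do $t$ and $\Xi$, so Sec. II applies to each replica.

We call each term of (5.1) a *mark*. It has one barred and one unbarred leg, in different replicas. Points of level $k$ are *separated* if their mutual distances are at least $\rho_k$. The basic amplitudes are $T_0=1$ and

$$T_k=\sum_{y_1,\dots,y_4\ \rm separated}\ \prod_{l=1}^4f_k(y_l)\ \Big\langle t_0^4\prod_{i=1}^{k-1}Y_i(0)^m\ \bar t_{y_1}\bar t_{y_2}\bar t_{y_3}\bar t_{y_4}\Big\rangle .\tag{5.2}$$

To estimate Wick sums, note that (3.3) gives $G(x)\le C\gamma_k^2\chi_k(x)$ with $\chi_k(x)=1+[\rho_k/(1+|x|)]^{1.1}$. Since $2.2<3$,

$$\sum_yf_k(y-u)\,\chi_k(y-y')^2\le C\gamma_k^{-2}\quad\text{for all }u,y'.$$

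Sum over positions from the highest level downward. Within a level the edges join the marks into paths and cycles, which are bounded by Cauchy–Schwarz. We obtain the following rule.

**(P)** A mark of level $k$ contributes at most $C\gamma_k^{-2}$. An edge whose higher end has level $k$ contributes at most $C\gamma_k^2$.

After the powers are distributed over the legs, an edge between levels $k\le k'$ retains the factor $\gamma_{k'}/\gamma_k$. By (3.8), the sum over the possible partners of a leg converges. If each level has a bounded number of marks, the sum over all pairings therefore costs a constant per level.

### B. Contribution of one level

Consider a dressed vertex $t_u^4Y_1(u)^m\cdots Y_k(u)^m$, and go through its levels from below. Let $b$ and $b'$ be the numbers of its legs that are not yet paired before and after level $i$. They are even, and they are at least four because the charge is four. We assign each edge to the level of its higher end.

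By (P), level $i$ contributes at most $C\gamma_i^{\,b-b'}$ for each of the at most $C(b+2m+1)^{2m}$ ways to treat its legs. The powers of $\gamma$ telescope. A gap between levels that is crossed by $b$ edges retains a factor at most $K^{-(b-4)/3}$, which we share equally between its two sides.

For later use we also give each level the factor $b'!/b!\le(b+2m)^{2m}$. Even with this factor, the terms with $(b,b')\ne(4,4)$ sum to at most $CK^{-1/3}$, uniformly in $b$.

If $b=b'=4$, four lines cross the level, each passing through a possibly empty sequence of marks. The other marks form closed loops. We evaluate these terms with (3.4), using (3.3) for domination, up to errors that vanish for large $K$ and $L$.

A loop with $\nu\ge2$ marks is $O(n^{-\nu/2})$, by the Hilbert–Schmidt bound. For a line through $\nu$ marks in a given order, put $|y_l-u|=\rho_ie^{s_l}$. Newton's theorem for the angular integrals gives the weight

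$$n^{-\nu}\int_{[0,n]^\nu}d^\nu s\ \prod_{l<\nu}e^{-\max(s_l-s_{l+1},\,0)}\ \xrightarrow[n\to\infty]{}\ \frac1{\nu!}.\tag{5.3}$$

After summing over orders, each assignment of the $m$ marks to the four lines thus has weight tending to one. Configurations with two marks closer than $\rho_i$ have vanishing weight as $n\to\infty$, because their $s_l$ differ by at most $\ln2$.

We call level $i$ a *cut* if $b=4$ and the four incoming edges end on separated marks of level $i$. There are $4^m$ assignments, and at most $4\cdot3^m$ of them leave some line without a mark. Hence a level contributes at most $2\cdot4^m$ in total, and at most

$$\Theta=5\cdot3^m$$

when it is not a cut. In particular,

$$T_k\le C\,(2\cdot4^m)^k .\tag{5.4}$$

### C. Lower bound

We next show that

$$T_{k_e}\ge(4^m/20)^{k_e}\,e^{-o(J)}.\tag{5.5}$$

In (5.2) we keep the term $\psi_0^4$ of $t_0^4$. At each level we keep only separated marks that transfer the whole charge from one replica to the other. At odd levels these are $m/2+2$ marks $\bar\psi\psi'$ and $m/2-2$ marks $\psi\bar\psi'$, and at even levels the numbers are exchanged. The four final legs are taken in the replica that carries the charge.

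Each retained monomial splits into neutral *pieces* $B_k$ with $0\le k<k_e$. The piece $B_k$ consists of the legs of levels $k$ and $k+1$ in the unprimed replica if $k$ is even, and in the primed replica if $k$ is odd. Level 0 is $\psi_0^4$. Put $W_k=W(B_k)$.

The product $\prod_kW_k$ contains all diagrams in which every line passes through an odd number of marks at each level. There are $(4^m-4\cdot2^m)/8$ such assignments per level. By (5.3),

$$\sum_{\rm retained}\ \prod f\ \prod_kW_k\ge c\,(4^m/10)^{k_e}.\tag{5.6}$$

It remains to compare the true averages with $\prod_kW_k$. Let $D_k=\ln(W_k/\langle B_k\rangle)\ge0$. Equations (2.7) and (3.8) give

$$D_k\le C_m\,\ell_k\ln K,\tag{5.7}$$

where $C_m$ depends only on $m$ once $K$ is large.

Take any set of pieces in one replica, some of them possibly conjugated. Call two successive pieces *linked* by a pairing if an edge crosses the gap between them. By neutrality, at least two edges then cross it. The gap inside each piece is always crossed by at least four edges. If $B_k$ has $\nu$ and $\nu'$ legs at its two levels, then $W_k$ is comparable to $\gamma_k^{\nu-4}\gamma_{k+1}^{\nu'+4}$.

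Use half of the decay across the gaps between pieces to sum over partners. The pairings that link a run of $s$ successive pieces then have total Wick weight at most

$$C^s\prod_{\rm pieces}W_k\ \prod_{\rm gaps}K^{-\ell/3},\tag{5.8}$$

where $\ell$ is the length of a gap, measured in $j$. Summing over decompositions into runs gives

$$\Big\langle\prod_{k\in S}B_k^{\pm}\Big\rangle\le\prod_{k\in S}\omega_k,\qquad\omega_k=(1+CK^{-1/3})\,W_k,\tag{5.9}$$

where $B^+=B$ and $B^-=\bar B$.

Now divide the pieces of one replica into $N$ classes according to $k$ modulo $2N$. By (3.7) and (5.7), for large $N$ the gap between successive pieces $k,k'$ of a class satisfies

$$K^{-\ell/3}\,e^{D_k+D_{k'}}\le K^{-1}.$$

Within a class, renumber the pieces $1,2,\dots$ from below. Let $\beta_s=\langle B_s\rangle$ and $Z_s=\langle B_1\cdots B_s\rangle$, with $Z_0=1$. Decompose the pairings according to the linked run that contains the top piece. Then (2.4) and (5.8) give

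$$\langle B_1\cdots B_{s-1}\bar B_s\rangle\le Z_{s-1}\beta_s+\sum_{i=1}^{s-1}(C/K)^i\,Z_{s-1-i}\,\beta_{s-i}\cdots\beta_s .$$

Assume inductively that $Z_l\ge\frac12Z_{l-1}\beta_l$ for $l<s$. The right side is then at most $(1+C/K)Z_{s-1}\beta_s$, and (2.6) yields

$$Z_s\ge(1-C/K)\,Z_{s-1}\beta_s .\tag{5.10}$$

This closes the induction.

To combine the classes, return to the original numbering and define

$$D(S)=\ln\frac{\prod_{k\in S}\omega_k}{\langle\prod_{k\in S}B_k\rangle}\ge0.$$

For disjoint sets, (2.5) and (5.9) imply $D(S\cup S')\le2D(S)+2D(S')$. Together with (5.10), this bounds the average of each retained monomial from below by

$$\prod_kW_k\ \exp\Big[-2^N\sum_k\big(D_k+CK^{-1/3}\big)\Big].\tag{5.11}$$

Finally, apply Jensen's inequality with the probability proportional to the summand of (5.6). Each $W_k$ varies only by a bounded factor, so the positions at two consecutive levels have bounded density. If $\ell_k=1$, the mean of $D_k$ is therefore $o(1)$, by (3.6) and (5.7). The remaining $D_k$ sum to $o(J)$, by (3.7) and (5.7). Taking $K$ so large that $2^NCK^{-1/3}\le\ln2$ proves (5.5).

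### D. Factorization of the chain correlations

Choose $k_*\in\{0,\dots,k_e\}$ to maximize $T_k/(2\Theta)^k$. Then $T_{k_*}\ge1$, and

$$\sum_{i=0}^kT_i\,\Theta^{k-i}\le2\,T_{k_*}\qquad(k\le k_*).\tag{5.12}$$

Comparing (5.4) with (5.5) gives $k_*\ge(1-C_0/m)k_e$ for large $L$, with an absolute constant $C_0$.

We can now fix the data in (4.5). Put $J_*=j_{k_*}$, $\gamma_*=\gamma_{k_*}$ and

$$w_u=\prod_{k=1}^{k_*-1}Y_k(u)^m,\qquad h=\frac{1_{\tilde Q}}{\gamma_*|\tilde Q|},$$

where $\tilde Q$ is concentric with $Q$ and has side $4e^nK^{J_*}$. In rule (P), each source counts as half a mark of level $k_*$.

Consider a term $\Gamma(u_1,\dots,u_p)$ of $\mathcal C_j$. Call level $k$ *private* if $j_k\le j-2$, and *shared* otherwise. Put $\bar\gamma=\gamma(K^{j-1}/2)$ for $j\ge1$, and $\bar\gamma=\gamma(0)$ for $j=0$. An edge between the private parts of two different dressed vertices contributes at most $\bar\gamma^2$.

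For each pairing and each dressed vertex, locate its highest private cut $i$, with $i=0$ if there is none. If $i\ge1$, the legs below level $i$ and the four legs on which they end are paired among themselves. We make them one group in each replica, keep all other edges as pairs, and apply (2.4).

The conditions on the higher levels do not involve the pairing inside this group. Summing over the group therefore gives at most $CT_i$. The rest of level $i$ costs a constant, and each higher private level costs at most $\Theta$, by Sec. V B.

Let $b_l$ legs of the $l$th dressed vertex remain unpaired after its private levels, and put $b=\sum_lb_l$. These legs are paired with each other, with shared marks, or with sources. By (P) and (3.2), all such pairings, together with the shared levels, contribute at most

$$C^{J_*-j+1}(b+C)^b\,\bar\gamma^{\,b}\le C^{J_*-j+1}\prod_l\big(C^{b_l}\,b_l!\ \bar\gamma^{\,b_l}\big).$$

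The factorials were already included in the level bounds of Sec. V B. The last gap of each dressed vertex supplies $K^{-(b_l-4)/3}$, and its unused half absorbs $C^{b_l}$. A factor $\bar\gamma^4$ remains for each dressed vertex. Using (5.12), we arrive at

$$\Gamma(u_1,\dots,u_p)\le C^{J_*-j+1}\,\big(\bar\gamma^4\,T_{k_*}\big)^p .\tag{5.13}$$

The amplitude $T_{k_*}$ is unknown, but it will also appear in the lower bound for the first moment and cancel.

## VI. The self-energy at the critical point

### A. Decay of correlations

Define

$$\mu=g\,K^{3J_*}\gamma_*^4\,T_{k_*}=g\,K^{J_*}z(K^{J_*})^2\,T_{k_*},\qquad\delta'=\frac{\delta}{2(1+\delta)}.$$

Take $m>C_0/\delta'$ and $p>4/\delta'$. By (3.1), (3.7) and the lower bound on $k_*$, we have $\mu\ge L^{\delta'}$ for large $L$.

For $u\in Q$ we have $h\ge c\gamma_*f_{k_*}(\cdot-u)$. By positivity and translation invariance, the left side of (4.5) is at least $c\mu$.

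On the right side, (3.3) gives $\bar\gamma^2\le C_K\gamma_*^2K^{1.1(J_*-j)}$. There are $K^{3(J_*-j)}$ cubes of side $K^j$, each containing at most $K^{3jp}$ tuples. Hence (5.13) yields

$$\mathcal C_j\le C_K\,\big(C\,K^{3-0.8p}\big)^{J_*-j}\,\mu^p .$$

Since $p>8$, for large $K$ the sum over $j$ in (4.5) is at most $C_K\mu$.

For the last term, (P) gives $\langle w_u^p\Xi^4\rangle\le C^{J_*+1}$. For large $K$ that term is therefore at most $CL^{4/p}\le C\mu$.

Thus (4.5) becomes

$$c\,\mu\le C_K\,|\kappa_4(\phi(h))|^{1-1/p}\,\mu .$$

The scale $K^{J_*}$ is good, so $\kappa_4(\phi(h))\to0$ by (3.5). This contradiction proves (1.2).

### B. Results for the scaling function

Split $G$ smoothly into dyadic shells of radius $\rho$. Split each shell into finitely many sectors, in each of which (2.3) applies to three fixed independent directions. One of these directions has $|e\cdot\mathbf k|\ge c|\mathbf k|$. Three summations by parts along it give, for $0<|\mathbf k|\le1$,

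$$\hat G(\mathbf k)\le C\sum_{\rho\ \rm dyadic}\rho^3\,\gamma(c\rho)^2\min\{1,(\rho|\mathbf k|)^{-3}\}.$$

Apply (1.2) with $\delta/2$ in place of $\delta$, and let $|\mathbf k|\le g^{1+\delta}$. By (2.2), the shells below radius $g^{-1-\delta/2}$ contribute at most $Cg^{-2-\delta}\le C|\mathbf k|^{-2+\delta/(1+\delta)}$. The others contribute at most $C|\mathbf k|^{-2+\eta_0}$. After decreasing $\eta_0$ if necessary,

$$\hat G(\mathbf k)\le C|\mathbf k|^{-2+\eta_0}.\tag{6.1}$$

At the critical point the self-energy is defined by

$$\Sigma(\mathbf k)-\Sigma(0)=\hat G(\mathbf k)^{-1}-2\sum_i(1-\cos k_i).$$

The subtracted term is at most $\mathbf k^2$, so (6.1) proves (1.3). For $g\le1$, in the notation of (1.1),

$$\sigma(x)\ge c\,g^{-\eta_0}x^{2-\eta_0}\qquad\text{for }x=|\mathbf k|/k_c\le c\,g^\delta .\tag{6.2}$$

At every nonzero interaction strength, the self-energy therefore exceeds the bare dispersion by a power of $|\mathbf k|$ as $\mathbf k\to0$. Taking $\delta=1$ gives one exponent $\eta_0$ that is valid for all $g$.

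The constants are uniform in $g$, so we may also let $g\to\infty$ with $r/g<0$ fixed. This limit is the XY model. If the limiting model has finite susceptibility, the finite-size criterion of Ref. [8] shows that $r>r_c$ for large $g$. Hence (1.2) passes to the XY model in every finite box, and by monotone convergence it holds up to and including the critical point.

## VII. Conclusion

We have proved that the critical self-energy of the classical Bose field in three dimensions scales anomalously, as the truncated flow equations of Ref. [2] predicted. The known inequality $\eta\ge0$ is replaced by $\eta\ge\eta_0>0$, and neither the existence of an exponent nor that of a scaling limit is assumed. The dimension enters chiefly through the expected number of intersections, $g\rho^3\gamma(\rho)^4$, which would grow like $\rho$ if $\eta$ vanished.

The result has three limitations. First, the proof uses compactness and gives no numerical value for $\eta_0$. Second, the onset is $|\mathbf k|\sim k_c^{1+\delta}$ rather than $k_c$, so (6.2) does not cover the limit $a\to0$ at fixed $|\mathbf k|/k_c$. Third, we have worked with the classical lattice theory throughout. We have not derived it from the quantum gas, and we make no claim about the shift of $T_c$.

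## Appendix A: Rigidity of the two-point function

The rotational invariance used in (R) belongs to the results of Ref. [9], and the continuation in the rotation angle below is the method used there. We include a derivation in the form we need.

By (2.3), the rescaled functions are equicontinuous away from the origin. A limit $\mathcal G$ has cubic symmetry, is reflection positive in the nine directions, and satisfies $\mathcal G(x)\le C(|x|^{-3/2}+|x|^{-1/2})$. For $x_1>0$ it has a representation

$$\mathcal G(x)=\int e^{-Ex_1+ip_2x_2+ip_3x_3}\,d\nu(E,p_2,p_3)$$

with $\nu\ge0$ and $E\ge0$. Similar representations hold along the diagonals.

The diagonal representations show that $\mathcal G(1+s_++s_-,\,s_+-s_-,\,0)$ is analytic and uniformly bounded for ${\rm Re}\,s_+>0$ when $s_->0$, and likewise with $s_+$ and $s_-$ exchanged. By the flat tube theorem [23], it extends with the same bound to $|\arg s_+|+|\arg s_-|<\pi/2$.

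Thus $\mathcal G(1+s,x_2,0)$ is analytic and bounded near the segment $x_2=iy$, $|y|<s$. As a function of $x_2$ it is the Fourier transform of a positive measure. The corresponding exponential moments are therefore finite and equal to the continuation [24]:

$$\int e^{-E(1+s)+p_2y}\,d\nu\le C\qquad(|y|<s).$$

Letting $s\to\infty$ shows that $|p_2|\le E$ on the support of $\nu$.

Now set $x=(R\cos\theta,R\sin\theta,x_3)$ with $R>0$ and $\theta=\theta_1+i\theta_2$, where $|\theta_1|\le\pi/3$. The integrand has modulus at most $\exp(-ER\cos\theta_1\,e^{-|\theta_2|})$. So $\mathcal G$ is analytic in this strip and of order $e^{3|\theta_2|/2}$.

The function has period $\pi/2$ in $\theta$, so it is entire. Its nonconstant Fourier modes would grow at least like $e^{4|\theta_2|}$, and they must vanish. The same holds for the other axes, so $\mathcal G=v(|x|)/|x|$.

Rotational invariance improves the support condition to $p_2^2+p_3^2\le E^2$. Hence $\Delta\mathcal G\ge0$, which means that $v$ is convex. Since $v$ grows sublinearly, it is nonincreasing.

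## Appendix B: Vanishing of the fourth cumulant

Rescale $\phi$ along a sequence of good scales so that its covariance tends to $1/|x|$. Let $U$ be minus its connected four-point function. By (2.4) and (2.6), $U$ is nonnegative and is at most the sum of any two of the three Wick terms. By (3.3), a subsequence converges weakly to a symmetric function $\mathcal U$ with the same bounds. We show that $\mathcal U=0$ almost everywhere, which gives (3.5).

Let the test function $f$ and the observable $F$ be supported on opposite sides of a coordinate plane, with reflection $\vartheta$. Reflection positivity gives

$$|\langle\phi(\Delta f)F\rangle|^2\le\langle\phi(\Delta f)\,\vartheta\phi(\Delta f)\rangle\,\langle F\,\vartheta F\rangle .$$

The first factor tends to zero because $1/|x|$ is harmonic, and the second is bounded for products of smeared fields. Hence $\mathcal U$ is harmonic in each point outside the smallest axis-parallel box containing the other points.

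Write $x_{ij}=x_i-x_j$. The limit $\mathcal U_3=\lim_{|x_1|\to\infty}|x_1|\,\mathcal U$ exists and does not depend on the direction. It is symmetric in $x_2,x_3,x_4$ and is at most the sum of any two of $1/|x_{23}|$, $1/|x_{24}|$, $1/|x_{34}|$. In particular $\mathcal U_3\le3/|x_{34}|$. Sending $x_1$ to infinity on the side of $x_3$ and $x_4$ shows that $\mathcal U_3$ is harmonic in $x_2$ outside the box spanned by $x_3,x_4$.

In the same way, $\mathcal U_2=\lim_{|x_2|\to\infty}|x_2|\,\mathcal U_3$ lies in $[0,2]$ and is harmonic for $x_3\ne x_4$. It is therefore constant. The maximum principle gives

$$\mathcal U_2\le3\,{\rm cap}({\rm box})/|x_{34}|,$$

where cap is the Newtonian capacity of the box spanned by $x_3,x_4$. As $x_{34}$ approaches a coordinate axis, this box shrinks to a segment and its capacity vanishes. Thus $\mathcal U_2=0$.

A nonnegative harmonic function outside a box that is $o(1/|x|)$ at infinity vanishes identically. In almost every configuration, some point lies outside the box spanned by the others. We conclude first that $\mathcal U_3=0$, and then that $\mathcal U=0$.

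## References

[1] G. Baym, J.-P. Blaizot, M. Holzmann, F. Laloë, and D. Vautherin, Phys. Rev. Lett. **83**, 1703 (1999); Eur. Phys. J. B **24**, 107 (2001).

[2] N. Hasselmann, S. Ledowski, and P. Kopietz, Phys. Rev. A **70**, 063621 (2004).

[3] F. Benitez *et al.*, Phys. Rev. E **85**, 026707 (2012).

[4] M. H. Heinrich, A. Wowchik, and J. Berges, arXiv:2604.16290.

[5] M. Hasenbusch, Phys. Rev. B **100**, 224517 (2019).

[6] S. M. Chester *et al.*, J. High Energy Phys. 06 (2020) 142.

[7] J. Fröhlich, B. Simon, and T. Spencer, Commun. Math. Phys. **50**, 79 (1976); J. Fröhlich, R. Israel, E. H. Lieb, and B. Simon, *ibid.* **62**, 1 (1978).

[8] B. Simon, Commun. Math. Phys. **77**, 111 (1980); E. H. Lieb, *ibid.* **77**, 127 (1980); V. Rivasseau, *ibid.* **77**, 145 (1980).

[9] Z. Qiu, arXiv:2611.35889; *Universal rotational invariance of three-dimensional spin models*, arXiv:2612.26587.

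[10] H. Duminil-Copin and R. Panis, Commun. Math. Phys. **406**, 56 (2025).

[11] M. Reehorst, arXiv:2610.20701.

[12] See K. Pohlmeyer, Commun. Math. Phys. **12**, 204 (1969).

[13] M. Aizenman, Commun. Math. Phys. **86**, 1 (1982); J. Fröhlich, Nucl. Phys. B **200**, 281 (1982).

[14] D. Brydges, J. Fröhlich, and T. Spencer, Commun. Math. Phys. **83**, 123 (1982); D. Brydges, J. Fröhlich, and A. D. Sokal, *ibid.* **91**, 117 (1983).

[15] D. van Engelenburg and M. Lis, Commun. Math. Phys. **399**, 85 (2023).

[16] J. Ginibre, Commun. Math. Phys. **16**, 310 (1970).

[17] F. Dunlop and C. M. Newman, Commun. Math. Phys. **44**, 223 (1975).

[18] A. Messager and S. Miracle-Solé, J. Stat. Phys. **17**, 245 (1977); A. D. Sokal, Ann. Inst. Henri Poincaré A **37**, 317 (1982).

[19] C. M. Newman, Commun. Math. Phys. **41**, 1 (1975).

[20] O. Regev and N. Stephens-Davidowitz, SIAM J. Discrete Math. **31**, 749 (2017).

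[21] M. Aizenman and H. Duminil-Copin, Ann. Math. **194**, 163 (2021).

[22] P. Erdős and G. Szekeres, Compositio Math. **2**, 463 (1935).

[23] H. Epstein, in *Axiomatic Field Theory*, edited by M. Chrétien and S. Deser (Gordon and Breach, New York, 1966).

[24] E. Lukacs, *Characteristic Functions*, 2nd ed. (Griffin, London, 1970), Chap. 7.
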